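\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\id}{\operatorname{id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\GS}{\operatorname{GS}}
\newcommand{\spr}{\operatorname{spr}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\per}{\mathrm{per}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title[Ground states and gluing]{Ground states and gluing for quantum spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that two states on overlapping parts of a quantum spin chain which agree on an overlap of $\ell$ sites can be glued with a total error $O(1/\ell)$ in the nearest neighbour marginals. The rate is optimal. It follows that the ground states of any chain, gapped or not, are the states that are geodesic up to this error, that any chain is frustration free up to $O(1/\ell^2)$ per site, and that the energy of a ring of length $L$ lies at most $O(1/L)$ below its bulk value. We also give a necessary and sufficient condition, in terms of finite rings, for the ground state to be unique.
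\end{abstract}

\section{Introduction and statement of the main result}

Let $U=\bigotimes_{x\in\mathbb Z}M_d(\mathbb C)$ be the UHF algebra of a quantum spin chain, and let $U_X$ be the subalgebra belonging to $X\subseteq\mathbb Z$. A nearest neighbour interaction is a bounded family of self-adjoint elements $h_x\in U_{[x,x+1]}$. Every interaction of finite range has this form after a grouping of the sites. The interaction defines a flow $\alpha$ on $U$, generated by the closure of the derivation
$$
\delta(a)=i\sum_x[h_x,a]
$$
on the local elements. A state $\omega$ is a ground state when $-i\omega(a^*\delta(a))\geq0$ for all local $a$. The ground states form a closed face $\GS(\alpha)$ in the state space, \cite{BR}.

In \cite{Th1} Thomsen asked how large the set of ground states of a flow on a UHF algebra can be, and gave a complete answer for generalized gauge actions. Their ground states are the states carried by the geodesics in a Bratteli diagram. Later work has realized very general families of equilibrium states by specially constructed flows, \cite{ET}, \cite{Th2}, but it does not describe the ground states of a given interaction with non-commuting terms.

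The description by geodesics rests on an elementary fact: two paths through the same vertex can be cut there and recombined. In terms of states, two probability measures that agree on the overlap of their domains have a common extension, \cite{Vo}. The same fact is behind dynamic programming, and behind the classical case of Ma\~n\'e's lemma, \cite{Ma}, that a potential is cohomologous to one which is bounded below by its least mean value. For quantum states the fact is false, because a spin cannot be maximally entangled with both of its neighbours. Substitutes exist when there is a spectral gap, \cite{Ha}, or when a conditional mutual information is small, \cite{FR}. Without such assumptions the standard tool is to delete a bond, at a cost of order one. We show here that gluing is always possible, and that the cost is inversely proportional to the length of the overlap.

For an element $h$ and a functional $f$ on a tensor product of two $C^*$-algebras, one of them finite dimensional, set
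$$
\|h\|_\wedge=\inf\Big\{\sum_j\|a_j\|\|b_j\|:\ h=\sum_ja_j\otimes b_j\Big\},\qquad
\|f\|_\vee=\sup_{\|a\|,\|b\|\leq1}|f(a\otimes b)| .
$$
These norms are dual to each other. When one factor is $M_d(\mathbb C)$ we have $\|h\|\leq\|h\|_\wedge\leq d^2\|h\|$ and $\|f\|_\vee\leq\|f\|\leq d^2\|f\|_\vee$. The main result is the following.

\begin{thm}\label{MAIN0}
Let $\ell\geq2$, let $A_1,\dots,A_{\ell+1}$ be full matrix algebras and set $B=A_1\otimes\cdots\otimes A_\ell$. For every state $\sigma$ on $B\otimes A_{\ell+1}$ there is a unital completely positive map $\Gamma:B\otimes A_{\ell+1}\to B$ with the following property. If $A_0$ is a unital $C^*$-algebra and $\rho$ is a state on $A_0\otimes B$ with $\rho|_B=\sigma|_B$, then $\varphi=\rho\circ(\id\otimes\Gamma)$ agrees with $\rho$ on each of $A_0,\dots,A_\ell$, agrees with $\sigma$ on $A_{\ell+1}$, and satisfies
\begin{equation}\label{glue}
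\sum_{j=0}^{\ell-1}\big\|(\varphi-\rho)|_{A_j\otimes A_{j+1}}\big\|_\vee+\big\|(\varphi-\sigma)|_{A_\ell\otimes A_{\ell+1}}\big\|_\vee\ \leq\ \frac4{\ell+1}.
\end{equation}
\end{thm}

Nothing is assumed about the states, and the bound does not depend on any dimension. It is the sum of the errors over all $\ell+1$ bonds which is of order $1/\ell$.

From now on $J>0$ is a number with $\|h_x\|_\wedge\leq J$ for all $x$. We write $H_{[a,b]}=\sum_{x=a}^{b-1}h_x$, and $\tau$ is the right shift on $U$. When the interaction is translation invariant, $e_0$ denotes its ground state energy per site.

\begin{cor}\label{FF}
Let $2\leq\ell<n$ and let $E$ be the lowest eigenvalue of $H=H_{[1,n]}$.
\begin{enumerate}
\item $H-E+4Jn/\ell^2$ is a sum of positive operators, each supported on an interval of at most $2\ell$ sites.
\item There is a unit vector with Schmidt rank at most $d^{2\ell}$ across every bond and energy at most $E+4Jn/\ell^2$.
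\item For fixed $d$ and $J$, a deterministic algorithm computes $E$ with error at most $\epsilon n$, $0<\epsilon\leq 1$, in time $\mathrm{poly}(n)\exp(O(\epsilon^{-1/2}))$. In particular a constant error is achieved in time $\exp(O(\sqrt n))$.
\item If the interaction is translation invariant, there is $u=u^*\in U_{[1,2\ell-1]}$ such that
$$
h_1+u-\tau(u)\ \geq\ e_0-\frac{4J}{\ell^2}.
$$
\end{enumerate}
\end{cor}

Deleting every $\ell$'th bond, as in \cite{An}, gives these statements with $1/\ell$ in place of $1/\ell^2$ and $\epsilon^{-1}$ in place of $\epsilon^{-1/2}$. To our knowledge nothing better has been proved without a gap or an area law; see \cite{Hu} and \cite{DB}. Item (4) is a quantum version of Ma\~n\'e's lemma. It also gives the rate of convergence of the hierarchy of locally translation invariant relaxations, which was studied numerically in \cite{KSDN}. The exponents in \eqref{glue} and in (4) are optimal by Example \ref{optimal}.

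Gluing extends the description by geodesics to all chains. For an interval $I$ with more than $2\ell$ sites, let $\partial_\ell I$ consist of its first $\ell$ and its last $\ell$ sites.

\begin{thm}\label{GEO}
The following conditions on a state $\omega$ of $U$ are equivalent. In (2) and (3), $\ell\geq2$ is arbitrary and $I$ is an arbitrary interval with more than $2\ell$ sites.
\begin{enumerate}
\item $\omega$ is a ground state.
\item $\omega(H_I)\leq\varphi(H_I)+8J/(\ell+1)$ for all states $\varphi$ on $U_I$ that agree with $\omega$ on $U_{\partial_\ell I}$.
\item There is a self-adjoint boundary term $K\in U_{\partial_\ell I}$ such that
$$
\omega(H_I+K)\leq\min\spec(H_I+K)+8J/\ell .
$$
\end{enumerate}
\end{thm}

The usual variational principle, Theorem 6.2.52 in \cite{BR}, fixes the state on the whole infinite complement of a region. Here only $2\ell$ spins are fixed, and the error is uniform in $\omega$, $I$ and the interaction.

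For a translation invariant interaction, let $H_L^\per$ be the Hamiltonian on the ring $\mathbb Z/L\mathbb Z$ and $E_L$ its lowest eigenvalue. A local element of $U$ is an observable on all sufficiently long rings. We call a sequence of states $\rho_n$ on rings of even lengths $L_n\to\infty$ \emph{low} when $\rho_n(H^\per_{L_n})-E_{L_n}\to0$. Let $\mathcal R$ be the set of states on $U$ that are limits, on the local elements, of low sequences.

\begin{thm}\label{RING}
Assume that the interaction is translation invariant.
\begin{enumerate}
\item $E_L\geq Le_0-4J/L$ for all $L\geq3$, and $\liminf_{L\to\infty}(E_L-Le_0)=0$.
\item $\alpha$ has exactly one ground state if and only if $\mathcal R$ has exactly one element.
\item If $E_L$ is a simple eigenvalue for all large even $L$, with a gap above it that is bounded below uniformly in $L$, then $\alpha$ has exactly one ground state.
\end{enumerate}
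\end{thm}

Conformal field theory predicts $E_L-Le_0\sim-\pi cv/(6L)$ for a critical chain with central charge $c$ and velocity $v$, \cite{BCN}, \cite{Af}. By (1) no chain falls below its bulk energy by more than this order, and Proposition \ref{cover} gives $cv\leq6J$ whenever the prediction holds. Under the assumption in (3) it was known that the limits of the finite ground states are gapped in their own representations, \cite{Ta1}. For the spin one Heisenberg chain, uniqueness among translation invariant ground states is the subject of \cite{Ta2}.

The proofs use a continuous time form of the quantum transfer matrix of \cite{Su}. The exchange of space and imaginary time is also the basis of the recent work on the Haldane gap, \cite{OAI}. The idea that a long window allows a fine energy resolution at a small cost in entanglement comes from the polynomial approximations in \cite{AKLV} and \cite{KAA}. We obtain this trade-off without logarithmic losses from the subharmonicity of products of eigenvalues. We do not know the best constant in \eqref{glue}, and our argument gives no rate for the lower limit in Theorem \ref{RING}(1).

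\section{Transfer operators on rings}\label{sec2}

A \emph{ring} of length $N\geq3$ consists of finite dimensional Hilbert spaces $\mathcal H_j$ and self-adjoint operators $v_j\in B(\mathcal H_j)$ and $h_j\in B(\mathcal H_j)\otimes B(\mathcal H_{j+1})$, $j\in\mathbb Z$, all periodic in $j$ with period $N$. We assume that $\|h_j\|_\wedge\leq J$. No bound is imposed on $v_j$ or on $d_j=\dim\mathcal H_j$. The $k$-fold cover of the ring has the Hamiltonian
$$
H^{(k)}=\sum_{j\in\mathbb Z/kN\mathbb Z}(v_j+h_j)\quad\text{on}\quad\bigotimes_{j\in\mathbb Z/kN\mathbb Z}\mathcal H_j ,
$$
and we denote its lowest eigenvalue by $E^{(k)}$. Set $D=d_1\cdots d_N$ and $\Pi=\{z\in\mathbb C:\Real z\geq0\}$. The Hilbert--Schmidt norm is written $\|\cdot\|_2$. We refer to \cite{Si} for the facts on trace ideals and exterior powers used below.

\begin{lemma}\label{transfer}
There are Hilbert spaces $\mathcal F_0,\dots,\mathcal F_N$ with $\mathcal F_N=\mathcal F_0$ and Hilbert--Schmidt operators $T_j(z):\mathcal F_j\to\mathcal F_{j-1}$, continuous in $z\in\Pi$ and analytic in its interior, such that
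\begin{enumerate}
\item $\|T_j(is)\|_2\leq d_je^{J|s|}$ for $s\in\mathbb R$, and
\item $T(z)=T_1(z)\cdots T_N(z)$ satisfies $\Tr T(z)^k=\Tr e^{-zH^{(k)}}$ for all $k\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In finite dimensions the infimum defining $\|\cdot\|_\wedge$ is attained. We can therefore write
$$
-h_j=\sum_{\mu\in F_j}w_\mu\,a_\mu\otimes b_\mu ,
$$
periodically in $j$, where $F_j$ is finite, $a_\mu$ and $b_\mu$ are contractions, $w_\mu>0$ and $\sum_{\mu\in F_j} w_\mu\leq J$. Let $X_j$ be the set of sequences $x=((s_1,\mu_1),\dots,(s_m,\mu_m))$ with $m\geq0$, $0<s_1<\dots<s_m<1$ and $\mu_p\in F_j$. Write $|x|=m$. Give $X_j$ the measure $w_{\mu_1}\cdots w_{\mu_m}\,ds_1\cdots ds_m$, the empty sequence having mass one, and set $\mathcal F_j=L^2(X_j)$. Then
\begin{equation}\label{poisson}
\int_{X_j}r^{|x|}\,dx\leq e^{Jr},\qquad r\geq0 .
\end{equation}

For almost all $(x,y)\in X_{j-1}\times X_j$ the times in $x$ and $y$ are distinct. List them together as $t_1<\dots<t_m$. Put $c_p=b_\mu$ when $(t_p,\mu)$ belongs to $x$, and $c_p=a_\mu$ when it belongs to $y$. All the $c_p$ act on $\mathcal H_j$, and we set
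$$
\kappa_j(z;x,y)=\Tr\Big(e^{-z(1-t_m)v_j}c_me^{-z(t_m-t_{m-1})v_j}\cdots c_1e^{-zt_1v_j}\Big).
$$
Let $T_j(z)$ have the kernel $(\sqrt z\,)^{|x|+|y|}\kappa_j(z;x,y)$, with the principal square root. Since $|\kappa_j|\leq d_je^{\|v_j\|\Real z}$, it follows from \eqref{poisson} that
$$
\|T_j(z)\|_2\leq d_je^{\|v_j\|\Real z}e^{J|z|}.
$$
This proves (1). Continuity and analyticity follow by dominated convergence.

To prove (2), write $H^{(k)}=V+W$ with $V=\sum v_j$ and $W=\sum h_j$. The Dyson series is
$$
e^{-zH^{(k)}}=\sum_{m\geq0}z^m\int_{0<t_1<\dots<t_m<1}e^{-z(1-t_m)V}(-W)\cdots(-W)e^{-zt_1V}\,dt .
$$
Insert the decompositions of the $-h_j$ and sort the insertions by the bond on which they occur. Each term is then an elementary tensor, so its trace is a product over the sites. We obtain the absolutely convergent integral
$$
\Tr e^{-zH^{(k)}}=\int\prod_{j\in\mathbb Z/kN\mathbb Z}z^{|x_j|}\,\kappa_j(z;x_{j-1},x_j)\,dx_j .
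$$
This is the trace of the cyclic product of the $kN$ Hilbert--Schmidt kernels.
\end{proof}

The operator $T(z)$ is of trace class. Let $\lambda_1(z),\lambda_2(z),\dots$ be its non-zero eigenvalues, repeated according to algebraic multiplicity, ordered by decreasing modulus and followed by zeros if necessary.

\begin{lemma}\label{eigen}
Assume that $\liminf_kE^{(k)}/k\geq0$. For $t>0$, $0<\theta<\pi/2$ and $n\geq1$,
$$
|\lambda_n(t)|\leq D\,n^{-N\theta/\pi}\,(\cos\theta)^{-2NJt/\pi}.
$$
\end{lemma}

\begin{proof}
Let $z\in\Pi$. By Lidskii's theorem,
$$
\sum_{k\geq1}w^k\Tr T(z)^k=\sum_n\frac{\lambda_n(z)w}{1-\lambda_n(z)w}
$$
for small $w$. The right hand side has a pole at $1/\lambda_1(z)$ unless $\lambda_1(z)=0$. Since $|\Tr T(z)^k|\leq D^ke^{-E^{(k)}\Real z}$ by Lemma \ref{transfer}(2), we find that
\begin{equation}\label{radius}
|\lambda_1(z)|\leq\limsup_k|\Tr T(z)^k|^{1/k}\leq D .
\end{equation}

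Fix $n$ and consider
$$
u(z)=\frac1n\log|\lambda_1(z)\cdots\lambda_n(z)|-\log D=\frac1n\log\spr\big(\Lambda^nT(z)\big)-\log D,
$$
where $\Lambda^n$ is the exterior power and $\spr$ the spectral radius. The spectral radius is upper semi-continuous, and by Vesentini's theorem its logarithm is subharmonic along an analytic family of operators; see \cite{Ra}. Thus $u$ is upper semi-continuous on $\Pi$ and subharmonic, or identically $-\infty$, in the interior. By \eqref{radius}, $u\leq0$ on $\Pi$.

The norm of $\Lambda^nT_j$ is the product of the $n$ largest singular values of $T_j$. By the inequality between the geometric and arithmetic means it is at most $(\|T_j\|_2^2/n)^{n/2}$. Since $\Lambda^nT=\Lambda^nT_1\cdots\Lambda^nT_N$, Lemma \ref{transfer}(1) gives
$$
u(is)\leq f(s):=\min\Big\{0,\ N\big(J|s|-\tfrac12\log n\big)\Big\}.
$$
The function $f$ is bounded and continuous, and $u$ is bounded above. By the Phragm\'en--Lindel\"of principle, $u$ is dominated by the Poisson integral of $f$. Hence
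\begin{align*}
u(t)&\leq\int_{\mathbb R}f(s)\frac{t\,ds}{\pi(t^2+s^2)}\leq N\int_{|s|\leq t\tan\theta}\big(J|s|-\tfrac12\log n\big)\frac{t\,ds}{\pi(t^2+s^2)}\\
&=-\frac{2NJt}\pi\log\cos\theta-\frac{N\theta}\pi\log n .
\end{align*}
The lemma follows because $|\lambda_n|\leq|\lambda_1\cdots\lambda_n|^{1/n}$.
\end{proof}

\begin{prop}\label{cover}
For every ring of length $N\geq3$,
$$
\liminf_{k\to\infty}\frac{E^{(k)}}k-E^{(1)}\ \leq\ -\frac{2NJ}\pi\log\cos\frac\pi N\ \leq\ \frac{4J}N .
$$
The middle term is asymptotic to $\pi J/N$.
\end{prop}

\begin{proof}
By adding a constant to $v_1$ we may assume that the lower limit is $0$. Let $\pi/N<\theta<\pi/2$. By Lemma \ref{transfer}(2), Lidskii's theorem and Lemma \ref{eigen},
$$
e^{-tE^{(1)}}\leq\Tr e^{-tH^{(1)}}=\sum_n\lambda_n(t)\leq D\,(\cos\theta)^{-2NJt/\pi}\sum_nn^{-N\theta/\pi}.
$$
The last sum is finite and independent of $t$. Take logarithms, divide by $t$ and let $t\to\infty$. Then let $\theta\downarrow\pi/N$. This gives the first inequality. The second holds because $-x^{-2}\log\cos x$ increases on $]0,\pi/2[$ and $18\log2<4\pi$.
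\end{proof}

\begin{cor}\label{casimir}
Consider a translation invariant nearest neighbour interaction on $\mathbb Z^r$ with $\|h\|_\wedge\leq J$ on every bond and ground state energy $e_0$ per site. For $L\geq3$, the ground state energy per site on the torus $(\mathbb Z/L\mathbb Z)^r$ is at least $e_0-4rJ/L^2$.
\end{cor}

\begin{proof}
Let $e(L_1,\dots,L_r)$ be the energy per site on the torus with the indicated sides. This torus is a ring of length $L_1$ whose sites are cross sections, with bond norms at most $JL_2\cdots L_r$. Proposition \ref{cover} gives
$$
\liminf_ke(kL_1,L_2,\dots,L_r)\leq e(L_1,\dots,L_r)+4J/L_1^2 .
$$
Apply this in each direction in turn, and use that $e(L_1,\dots,L_r)\to e_0$ when all sides tend to infinity.
\end{proof}

\begin{example}\label{XY}
For the isotropic XY chain, $h=\frac12(\sigma^x\otimes\sigma^x+\sigma^y\otimes\sigma^y)$, we can take $J=1$. The solution in \cite{LSM} gives $E_L=-2/\sin(\pi/L)$ for even $L$, and $e_0=-2/\pi$. Hence
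$$
E_L\leq Le_0-\frac\pi{3L}
$$
for even $L$. The asymptotic constant $\pi$ in Proposition \ref{cover} is therefore within a factor $3$ of the best possible.
\end{example}

\section{The main result}

We need the following standard consequence of the uniqueness of purifications. Let $\nu$ be a state on $B=B(\mathcal H)$, $\dim\mathcal H<\infty$. Choose a finite dimensional Hilbert space $\mathcal K$ and a unit vector $\xi\in\mathcal K\otimes\mathcal H$ whose vector state $\omega_\xi$ is $\nu$ on $B$ and faithful on $B(\mathcal K)$.

\begin{lemma}\label{purify}
Let $A$ be a unital $C^*$-algebra.
\begin{enumerate}
\item A state on $A\otimes B$ which extends $\nu$ equals $\omega_\xi\circ(\Phi\otimes\id)$ for a unital completely positive map $\Phi:A\to B(\mathcal K)$.
\item A state on $B(\mathcal K)\otimes A$ which agrees with $\omega_\xi$ on $B(\mathcal K)$ equals $\omega_\xi\circ(\id\otimes\Gamma)$ for a unital completely positive map $\Gamma:A\to B$.
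\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the GNS space has the form $\mathcal L\otimes\mathcal H$, with $A$ acting on $\mathcal L$ by a representation $\pi$. The cyclic vector induces $\nu$ on $B$, so it equals $(V\otimes1)\xi$ for an isometry $V:\mathcal K\to\mathcal L$. Take $\Phi=V^*\pi(\cdot)V$. In (2) the same argument gives a unital map into $pBp$, where $p$ is the support of $\nu$. Add $\chi(\cdot)(1-p)$ for any state $\chi$ on $A$.
\end{proof}

In the next two lemmas $\ell\geq2$, $A_0,\dots,A_{\ell+1}$ are full matrix algebras and $B=A_1\otimes\cdots\otimes A_\ell$. We are given states $\rho$ on $A_0\otimes B$ and $\sigma$ on $B\otimes A_{\ell+1}$ that agree on $B$. Together they define a linear functional $\Psi$ on the sum of these two algebras. In general $\Psi$ is not positive.

\begin{lemma}\label{energy}
Let $H=\sum_{j=0}^{\ell+1}v_j+\sum_{j=0}^\ell h_j$, where $v_j\in A_j$ and $h_j\in A_j\otimes A_{j+1}$ are self-adjoint and $\|h_j\|_\wedge\leq J$. Then
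$$
\min\spec H\leq\Psi(H)+\frac{4J}{\ell+1}.
$$
\end{lemma}

\begin{proof}
We may assume that $\min\spec H=0$. Apply Lemma \ref{purify}(1) with $\nu=\rho|_B$, once to $\rho$ and once to $\sigma$. We get unital completely positive maps $\Phi:A_0\to B(\mathcal K)$ and $\Phi':A_{\ell+1}\to B(\mathcal K)$ such that
$$
\rho(a\otimes b)=\omega_\xi(\Phi(a)\otimes b),\qquad\sigma(b\otimes c)=\omega_\xi(\Phi'(c)\otimes b).
$$
Form a ring of length $\ell+1$ from the sites $1,\dots,\ell$, with their terms in $H$, and one more site $\mathcal K$. The site $\mathcal K$ carries $\Phi(v_0)+\Phi'(v_{\ell+1})$. It is joined to site $1$ by $(\Phi\otimes\id)(h_0)$ and to site $\ell$ by $(\id\otimes\Phi')(h_\ell)$. All bond norms are at most $J$, and $\omega_\xi(H^{(1)})=\Psi(H)$. Thus $E^{(1)}\leq\Psi(H)$.

When $k\geq2$, each copy of $B$ in the $k$-fold cover lies between two different copies of $\mathcal K$. Therefore $H^{(k)}$ is a sum of $k$ copies of the operator
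$$
(\Phi\otimes\id_B\otimes\Phi')(H)\in B(\mathcal K)\otimes B\otimes B(\mathcal K),
$$
which is positive by complete positivity. So $E^{(k)}\geq0$ for $k\geq2$, and Proposition \ref{cover} gives $E^{(1)}\geq-4J/(\ell+1)$.
\end{proof}

\begin{lemma}\label{state}
There is a state $\varphi$ on $A_0\otimes B\otimes A_{\ell+1}$ which agrees with $\Psi$ on every $A_j$ and satisfies \eqref{glue}.
\end{lemma}

\begin{proof}
Consider the real vector space of tuples $((g_j)_{j=0}^{\ell+1},(f_j)_{j=0}^\ell)$ of hermitian functionals, $g_j$ on $A_j$ and $f_j$ on $A_j\otimes A_{j+1}$. Let $\mathcal C$ be the set of tuples that are restrictions of a state on $A_0\otimes B\otimes A_{\ell+1}$. Let $\mathcal D$ be the set of tuples with $g_j=\Psi|_{A_j}$ for all $j$ and
$$
\sum_j\big\|f_j-\Psi|_{A_j\otimes A_{j+1}}\big\|_\vee\leq\frac4{\ell+1}.
$$
Both sets are compact and convex, and we must show that they meet.

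If they do not, some linear functional has a minimum on $\mathcal C$ which exceeds its maximum on $\mathcal D$. The functional is given by self-adjoint elements $v_j$ and $h_j$; let $H$ be their sum. The minimum on $\mathcal C$ is $\min\spec H$. By the duality of the norms, and since passing to the hermitian part does not increase $\|\cdot\|_\vee$, the maximum on $\mathcal D$ is $\Psi(H)+\frac4{\ell+1}\max_j\|h_j\|_\wedge$. This contradicts Lemma \ref{energy}.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{MAIN0}]
Choose $\mathcal K$ and $\xi$ for $\nu=\sigma|_B$. Apply Lemma \ref{state} to the pair $\omega_\xi$, $\sigma$, with $B(\mathcal K)$ as the first algebra. The resulting state $\varphi_0$ agrees with $\omega_\xi$ on $B(\mathcal K)$. By Lemma \ref{purify}(2), $\varphi_0=\omega_\xi\circ(\id\otimes\Gamma)$ for a unital completely positive $\Gamma:B\otimes A_{\ell+1}\to B$.

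Let $\rho$ be a state on $A_0\otimes B$ extending $\nu$, and write $\rho=\omega_\xi\circ(\Phi\otimes\id)$ by Lemma \ref{purify}(1). Then
$$
\varphi=\rho\circ(\id\otimes\Gamma)=\varphi_0\circ(\Phi\otimes\id).
$$
So $\varphi=\rho$ on $A_0$ and $\varphi=\varphi_0$ on $B\otimes A_{\ell+1}$. On $A_0\otimes A_1$ we have $\varphi-\rho=(\varphi_0-\omega_\xi)\circ(\Phi\otimes\id)$, and composition with $\Phi\otimes\id$ does not increase $\|\cdot\|_\vee$. All the assertions are therefore inherited from $\varphi_0$.
\end{proof}

For the ground states we shall need a version where the two states only agree approximately.

\begin{cor}\label{robust}
Let the algebras be as in Theorem \ref{MAIN0}. Let $\rho$ and $\sigma$ be states on $A_0\otimes B$ and $B\otimes A_{\ell+1}$, and set $\eta=\|\rho|_B-\sigma|_B\|$. There is a state $\varphi$ on $A_0\otimes B\otimes A_{\ell+1}$, equal to $\rho$ on $A_0$ and to $\sigma$ on $A_{\ell+1}$, such that
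$$
\varphi\Big(\sum_{j=0}^\ell g_j\Big)\leq\rho(g_0)+\sigma\Big(\sum_{j=1}^\ell g_j\Big)+\Big(\frac4{\ell+1}+(\ell+1)\eta\Big)\max_j\|g_j\|_\wedge
$$
for all self-adjoint $g_j\in A_j\otimes A_{j+1}$.
\end{cor}

\begin{proof}
Write $\sigma|_B-\rho|_B=\Delta_+-\Delta_-$, where $\Delta_\pm$ are positive of norm $\eta/2$. The states
$$
\rho'=\frac{\rho+\rho|_{A_0}\otimes\Delta_+}{1+\eta/2},\qquad\sigma'=\frac{\sigma+\Delta_-\otimes\sigma|_{A_{\ell+1}}}{1+\eta/2}
$$
agree on $B$. Moreover $\rho'=\rho$ on $A_0$, $\sigma'=\sigma$ on $A_{\ell+1}$, $\|\rho'-\rho\|\leq\eta$ and $\|\sigma'-\sigma\|\leq\eta$. Apply Theorem \ref{MAIN0} to $\rho'$ and $\sigma'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{FF}]
Divide $[1,n]$ into $m\geq2$ consecutive blocks of $\ell$ sites, the last possibly shorter, and let $B_1,\dots,B_m$ be their algebras. A \emph{consistent family} is a collection of states $\sigma_k$ on $B_k\otimes B_{k+1}$, $1\leq k<m$, such that $\sigma_{k-1}$ and $\sigma_k$ agree on $B_k$. It defines a functional $\Psi$ on $\sum_kB_k\otimes B_{k+1}$, a space which contains $H$.

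Let $\Gamma_k:B_k\otimes B_{k+1}\to B_k$ be the map which Theorem \ref{MAIN0} associates with $\sigma_k$. Define states $\rho_k$ on $B_1\otimes\cdots\otimes B_k$ by $\rho_1=\sigma_1|_{B_1}$ and $\rho_{k+1}=\rho_k\circ(\id\otimes\Gamma_k)$. By induction $\rho_k=\Psi$ on $B_k$, so the theorem applies at every step. The $k$'th step leaves the state on $B_1\otimes\cdots\otimes B_{k-1}$ unchanged and is exact on $B_{k+1}$. It adds at most $4/(\ell+1)$ to the total error on the bonds that touch the $k$'th block. Since $m-1<n/\ell$,
\begin{equation}\label{rounding}
E\leq\rho_m(H)\leq\Psi(H)+\frac{4Jn}{\ell(\ell+1)} .
\end{equation}

(1) The cone $\sum_k(B_k\otimes B_{k+1})_+$ is closed, because the terms of a sum are bounded by the sum. The functionals on the span of this cone that are non-negative on it are the non-negative multiples of the functionals $\Psi$. By \eqref{rounding} they are all non-negative on $H-E+4Jn/\ell^2$, which therefore belongs to the cone.

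(2) Let $\Psi$ come from an eigenvector for $E$. Decompose $\rho_1$ into vector states and each $\Gamma_k$ into Kraus operators. This writes $\rho_m$ as a mixture of vector states, one of which has energy at most $\rho_m(H)$. After the $k$'th step only $B_{k+1}$ lies to the right of the $k$'th block, and the later steps act to the right of that block. So each vector has Schmidt rank at most $d^\ell$ between consecutive blocks, and at most $d^{2\ell}$ across every bond.

(3) The minimum $F$ of $\Psi(H)$ over the consistent families satisfies $F\leq E\leq F+4Jn/\ell^2$. It is the value of a semidefinite program with $m-1$ density matrices of size at most $d^{2\ell}$ as variables, and the tracial states form a strictly feasible point. The ellipsoid method, \cite{GLS}, approximates $F$ in time polynomial in $n$, $d^{2\ell}$ and the number of digits. Take $\ell$ of order $\sqrt{J/\epsilon}$, or diagonalize $H$ if this is not less than $n$.

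(4) Set $G=h_1+\dots+h_\ell$. Let $\sigma$ be a state on $U_{[1,2\ell]}$ with $\sigma=\sigma\circ\tau^\ell$ on $U_{[1,\ell]}$. Its translates by multiples of $\ell$ form a consistent family. Dividing \eqref{rounding} by $m$ and letting $m\to\infty$ gives $\sigma(G)\geq\ell e_0-4J/(\ell+1)$. By the minimax theorem the minimum of $\sigma(G)$ over such $\sigma$ equals the supremum of $\min\spec(G+K-\tau^\ell(K))$ over self-adjoint $K\in U_{[1,\ell]}$. Hence
$$
G+K-\tau^\ell(K)\geq\ell e_0-4J/\ell
$$
for some $K$. The left hand side is $\ell(h_1+u-\tau(u))$ for
$$
u=\frac1\ell\sum_{j=0}^{\ell-1}\Big(\tau^j(K)-(h_1+\dots+h_j)\Big)\in U_{[1,2\ell-1]} . \qedhere
$$
\end{proof}

\begin{example}\label{optimal}
Suppose that $h_1+u-\tau(u)\geq e_0-\epsilon$ with $u\in U_{[1,2\ell-1]}$. Summing over the rotations of a ring of length $2\ell$ gives $E_{2\ell}\geq2\ell(e_0-\epsilon)$. For the chain in Example \ref{XY} this forces $\epsilon\geq\pi/(12\ell^2)$, so the order of the error in Corollary \ref{FF}(4) is optimal. By the proof just given, the bound in \eqref{glue} cannot be replaced by $o(1/\ell)$, even when $A_1,\dots,A_\ell$ are $2\times2$ matrix algebras.
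\end{example}

\section{On the ground states}

We use the following form of Theorem 6.2.52 in \cite{BR}. A state $\omega$ of $U$ is a ground state if and only if
\begin{equation}\label{var}
\omega(H_{[a-1,b+1]})\leq\omega'(H_{[a-1,b+1]})
\end{equation}
for every interval $[a,b]$ and every state $\omega'$ which agrees with $\omega$ on $U_{\mathbb Z\setminus[a,b]}$.

\begin{lemma}\label{fold}
Let $\omega$ be a ground state, $\ell\geq2$, $I$ an interval with more than $2\ell$ sites and $\varphi$ a state on $U_I$. Set $\eta=\|(\omega-\varphi)|_{U_{\partial_\ell I}}\|$. Then
$$
\omega(H_I)\leq\varphi(H_I)+\frac{8J}{\ell+1}+2(\ell+1)J\eta .
$$
\end{lemma}

\begin{proof}
Write $I=[a,b]$ and fold the chain at the middle of $I$ by setting
$$
A_0=U_{\mathbb Z\setminus I},\qquad A_j=U_{\{a+j-1,\,b-j+1\}}\ \ (1\leq j\leq\ell),\qquad A_{\ell+1}=U_{[a+\ell,\,b-\ell]} .
$$
For $0\leq j\leq\ell$ the element $g_j=h_{a+j-1}+h_{b-j}$ lies in $A_j\otimes A_{j+1}$, and $\|g_j\|_\wedge\leq2J$. Apply Corollary \ref{robust} to $\omega|_{A_0\otimes B}$ and $\varphi$. We obtain a state $\omega'$ on $U$ which equals $\omega$ on $A_0$ and $\varphi$ on $A_{\ell+1}$, and satisfies
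$$
\omega'(H_{[a-1,b+1]})\leq\omega(g_0)+\varphi(H_I)+\frac{8J}{\ell+1}+2(\ell+1)J\eta .
$$
Now use \eqref{var}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GEO}]
(1) $\Rightarrow$ (2) is Lemma \ref{fold} with $\eta=0$.

(2) $\Rightarrow$ (3): By the minimax theorem, the minimum of $\varphi(H_I)$ over the states in (2) is the supremum of $\min\spec(H_I+K)-\omega(K)$ over self-adjoint $K\in U_{\partial_\ell I}$. Since $8J/(\ell+1)<8J/\ell$, a suitable $K$ exists.

(3) $\Rightarrow$ (1): Let $\omega'$ agree with $\omega$ outside $[a,b]$. Given $\ell$, take $I=[a-\ell,b+\ell]$ and $K$ as in (3). Then
$$
(\omega'-\omega)(H_{[a-1,b+1]})=(\omega'-\omega)(H_I+K)\geq-8J/\ell .
$$
Letting $\ell\to\infty$ gives \eqref{var}.
\end{proof}

For the rest of the paper the interaction is translation invariant. For a state $\omega$ and integers $a<b$, set
$$
S_\omega(a,b)=\sum_{x=a+1}^b(\omega(h_x)-e_0).
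$$
The lowest eigenvalue $\epsilon_n$ of $H_{[1,n]}$ satisfies $|\epsilon_{m+n}-\epsilon_m-\epsilon_n|\leq J$, and hence $|\epsilon_n-ne_0|\leq J$. For a ground state $\omega$, \eqref{var} gives $\epsilon_n\leq\omega(H_I)\leq\epsilon_n+4J$ on every interval $I$ with $n$ sites. Consequently
\begin{equation}\label{bounded}
|S_\omega(a,b)|\leq6J,\qquad\omega\in\GS(\alpha).
\end{equation}
In particular $\omega(h_x)=e_0$ when $\omega$ is a translation invariant ground state.

We shall also use that a factor state is asymptotically a product: $\omega(cc')-\omega(c)\omega(c')\to0$ when $c$ is fixed and $c'$ is a bounded local element whose support moves to infinity. See Theorem 2.6.10 in \cite{BR}.

\begin{lemma}\label{close}
Let $\omega$ be a state on $U$ and $\nu$ a state on $U_{[1,\ell]}$, $\ell\geq2$. Let $b-a>\ell$ and $I=[a+1,b+\ell]$. Identify both halves of $\partial_\ell I$ with $[1,\ell]$ by translation, and set $\eta=\|\omega|_{U_{\partial_\ell I}}-\nu\otimes\nu\|$. There is a state $\varphi$ on the ring of length $L=2(b-a)$ which agrees with $\omega$ on $[a+\ell+1,b]$ and satisfies
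$$
\varphi(H_L^\per)-Le_0\leq2S_\omega(a,b)+\frac{8J}{\ell+1}+6(\ell+1)J\eta .
$$
\end{lemma}

\begin{proof}
The ring is covered by the arcs $I$ and $I+(b-a)$, and the last $\ell$ sites of each are the first $\ell$ sites of the other. Put a copy of $\omega|_{U_I}$ on each arc. Since $\nu\otimes\nu$ is invariant under the flip, the two copies differ by at most $2\eta$ on the overlap. Fold the ring as in Lemma \ref{fold}, with $A_0$ and $A_{\ell+1}$ the middle parts of the first and the second arc. Corollary \ref{robust} gives a state $\varphi$ which equals $\omega$ on $A_0$ and satisfies
$$
\varphi(H_L^\per)\leq\omega(H_{[a+\ell,b+1]})+\omega(H_I)+\frac{8J}{\ell+1}+4(\ell+1)J\eta .
$$
The first two terms add up to
$$
Le_0+2S_\omega(a,b)+\omega(H_{[b+1,b+\ell]})-\omega(H_{[a+1,a+\ell]}),
$$
and the last difference is at most $2(\ell-1)J\eta$.
\end{proof}

\begin{lemma}\label{limit}
Let $\omega$ be a factor state. Assume that there are integers $a_k\to-\infty$ and $b_j\to\infty$ such that $\omega\circ\tau^{a_k}$ and $\omega\circ\tau^{b_j}$ converge to the same state, and
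\begin{equation}\label{action}
\limsup_j\,\limsup_k\,S_\omega(a_k,b_j)\leq0 .
\end{equation}
Then $\omega$ is the limit of a low sequence on rings with $E_{L_n}-L_ne_0\to0$.
\end{lemma}

\begin{proof}
Fix $\ell$ and let $\nu$ be the restriction of the common limit to $U_{[1,\ell]}$. Since $\omega$ is a factor state, the number $\eta$ in Lemma \ref{close} for $(a,b)=(a_k,b_j)$ tends to $0$ when first $k$ and then $j$ tend to infinity. Letting also $\ell\to\infty$ we obtain states $\varphi_n$ on even rings which converge to $\omega$ and satisfy $\limsup_n(\varphi_n(H^\per_{L_n})-L_ne_0)\leq0$. By Corollary \ref{casimir},
$$
L_ne_0-4J/L_n\leq E_{L_n}\leq\varphi_n(H_{L_n}^\per),
$$
and both assertions follow.
\end{proof}

\begin{lemma}\label{recurrent}
Every translation invariant ground state is the barycenter of a probability measure for which almost all states satisfy the assumptions of Lemma \ref{limit}.
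\end{lemma}

\begin{proof}
Let $m$ be the central measure of the state. It is concentrated on the factor states, cf.\ Chapter 4 of \cite{BR}, and it is invariant under $\omega\mapsto\omega\circ\tau$ because the central measure is unique. It is supported in the closed face $\GS(\alpha)$. By \eqref{bounded},
$$
g(\omega)=\limsup_nS_\omega(0,n)
$$
is a bounded Borel function on $\GS(\alpha)$, and $S_\omega(a,b)=g(\omega\circ\tau^a)-g(\omega\circ\tau^b)$. The space $\GS(\alpha)\times\mathbb R$ is second countable. By Poincar\'e's recurrence theorem, for almost all $\omega$ the sequence $(\omega\circ\tau^n,g(\omega\circ\tau^n))$ accumulates at $(\omega,g(\omega))$ both for $n\to\infty$ and for $n\to-\infty$. This provides the sequences $b_j$ and $a_k$.
\end{proof}

\begin{lemma}\label{hered}
Let $\omega$ be the limit of a low sequence $(\rho_n)$. Then $\omega$ is a ground state, and every state dominated by a multiple of $\omega$ is the limit of a low sequence on the same rings.
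\end{lemma}

\begin{proof}
Set $G_n=H^\per_{L_n}-E_{L_n}\geq0$. For a local unitary $w$ the operators $w^*G_nw-G_n$ are uniformly bounded. Local elements are linear combinations of local unitaries, so $\rho_n(c^*G_nc)$ is bounded for every local $c$. Since $\rho_n(G_n)\to0$, the Cauchy--Schwarz inequality gives $\rho_n(c^*G_n)\to0$. Hence, for local $a$,
\begin{equation}\label{form}
\rho_n(a^*G_na)=\rho_n(a^*[G_n,a])+\rho_n(a^*aG_n)\ \to\ -i\omega(a^*\delta(a)).
\end{equation}
Thus $\omega$ is a ground state.

Let $(\mathcal H,\pi,\Omega)$ be its GNS representation and $H_\omega$ the Hamiltonian. A state $\psi$ dominated by a multiple of $\omega$ is given by a vector $y\Omega$ with $y\in\pi(U)'$. We have $e^{itH_\omega}\in\pi(U)''$ by Proposition 5.3.19 in \cite{BR}, so $H_\omega y\Omega=0$. The vectors $\pi(a)\Omega$ with $a$ local form a core for $H_\omega$. We can therefore choose local $a_m$ with $\pi(a_m)\Omega\to y\Omega$ and $-i\omega(a_m^*\delta(a_m))\to0$. By \eqref{form}, if $m=m(n)$ tends to infinity slowly enough, the states $\rho_n(a_m^*\,\cdot\,a_m)/\rho_n(a_m^*a_m)$ form a low sequence converging to $\psi$.
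\end{proof}

\begin{proof}[Proof of Theorem \ref{RING}]
The set $\mathcal R$ is not empty by compactness, it is invariant under translations, and $\mathcal R\subseteq\GS(\alpha)$ by Lemma \ref{hered}. By averaging there is a translation invariant ground state.

(1) The inequality is Corollary \ref{casimir} with $r=1$. The statement about the lower limit then follows from Lemmas \ref{recurrent} and \ref{limit}.

(2) If the ground state is unique, $\mathcal R$ has one element. Assume conversely that $\mathcal R=\{\omega_0\}$. Then $\omega_0$ is translation invariant, and it is pure by Lemma \ref{hered}. By Lemmas \ref{recurrent} and \ref{limit} it is the only translation invariant ground state.

Let $\omega$ be a pure ground state. The Ces\`aro means of $\omega\circ\tau^n$ converge to $\omega_0$ in both directions, since their limit points are translation invariant ground states. As $\omega_0$ is pure, Milman's theorem gives $a_k\to-\infty$ and $b_j\to\infty$ along which $\omega\circ\tau^n$ converges to $\omega_0$. Fix $\ell$ and apply Lemma \ref{fold} with $I=[a_k+1,b_j+\ell]$ and $\varphi=\omega_0|_{U_I}$. Since $\omega_0(h_x)=e_0$, we get
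$$
S_\omega(a_k,b_j)+S_\omega(b_j,b_j+\ell-1)\leq\frac{8J}{\ell+1}+2(\ell+1)J\eta .
$$
Both $\omega$ and $\omega_0$ are factor states, so $\eta\to0$ when first $k$ and then $j$ tend to infinity. The second term on the left also tends to $0$. As $\ell$ is arbitrary, \eqref{action} holds. Lemma \ref{limit} shows that $\omega\in\mathcal R$, that is, $\omega=\omega_0$. The closed face $\GS(\alpha)$ is the closed convex hull of its pure states, so $\GS(\alpha)=\{\omega_0\}$.

(3) Let $\psi_L$ be the ground state of the ring of even length $L$. Because of the gap, every low sequence satisfies $\|\rho_n-\psi_{L_n}\|\to0$. Let $\omega\in\mathcal R$. Then $\omega$ is translation invariant because the $\psi_L$ are invariant under rotations. It is pure by Lemma \ref{hered}, since two convergent low sequences on the same rings have the same limit.

For every large even $L$ apply Lemma \ref{close} with $a=-\lfloor L/4\rfloor$, $b=a+L/2$ and $\nu=\omega|_{U_{[1,\ell]}}$. Here $S_\omega(a,b)=0$, and $\eta\to0$ as $L\to\infty$ for fixed $\ell$. Letting $\ell$ grow slowly with $L$ and using (1), we obtain a low sequence on all large even rings which converges to $\omega$. Hence $\omega=\lim_L\psi_L$. So $\mathcal R$ has only one element, and (2) applies.
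\end{proof}

\end{document}
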